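\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Cb}{\mathbf{C}}
\newcommand{\T}{\intercal}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\fpras}{\mathsf{FPRAS}}

\title{Inapproximability for Colorings and General Spin Systems\\ with Unbalanced Dominant Phases}
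\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For antiferromagnetic 2-spin systems, approximating the partition function on $\Delta$-regular graphs is NP-hard throughout the non-uniqueness region of the infinite $\Delta$-regular tree. Galanis, \v{S}tefankovi\v{c} and Vigoda proved an analog for colorings and the antiferromagnetic Potts model with an even number of colors. Their criterion needs detailed knowledge of the dominant phases of the model on random regular bipartite graphs, and the odd case has remained open.

We show that one of their hypotheses is enough. For every ergodic spin system, antiferromagnetic or not, in which each dominant phase distinguishes the two sides of the bipartition, it is NP-hard to approximate the partition function within an exponential factor on $\Delta$-regular graphs of any prescribed girth. The dominant phases need not be non-degenerate, related by symmetries, or finite in number, and the proof does not identify them.

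It follows that approximately counting $k$-colorings is NP-hard for all $3\le k<\Delta$, and that the $q$-state antiferromagnetic Potts model at positive temperature is NP-hard to approximate in its entire tree non-uniqueness region, for all $q\geq 3$. We also remove the parity restriction on the number of colors from the hardness of counting hypergraph colorings.
\end{abstract}

\section{Introduction}

\subsection{Background}

A $q$-spin system is given by a symmetric $q\times q$ matrix $\B$ with non-negative entries. On a graph $G=(V,E)$, the weight of a configuration $\sigma:V\to[q]$ and the partition function are
\[
w_G(\sigma)=\prod_{uv\in E}B_{\sigma(u)\sigma(v)},\qquad Z_G=\sum_\sigma w_G(\sigma).
\]
In the antiferromagnetic Potts model, the diagonal entries of $\B$ equal a parameter $B\in[0,1)$ and the other entries equal $1$. When $B=0$, $Z_G$ counts proper colorings.

For antiferromagnetic 2-spin systems, the complexity of approximating $Z_G$ on $\Delta$-regular graphs is governed by the infinite $\Delta$-regular tree. There is an efficient approximation scheme in the interior of the region where the tree has a unique Gibbs measure \cite{Weitz,LLY}, and the problem is NP-hard where it has more than one \cite{Sly,SS,GSV16}. The same picture is conjectured for the antiferromagnetic Potts model.

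The main evidence on the hardness side is due to Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV}. They proved inapproximability on triangle-free $\Delta$-regular graphs when $B<1-q/\Delta$ and $q\ge4$ is \emph{even}. The parity enters because their reduction requires a classification of the dominant phases of the model, which they obtained only for even $q$. Galanis, Guo and Wang \cite{GGW} met the same obstacle for hypergraph colorings and posed the odd case again. To our knowledge it has not been resolved; the recent paper \cite{WXY}, for example, still quotes the restriction.

\subsection{Main Results}

We prove hardness without classifying the dominant phases. Below, $n$ is the number of vertices of the input and $g\geq3$ is an arbitrary fixed integer. All reductions are deterministic. In particular, each hardness result rules out an $\fpras$ unless $\mathrm{NP}=\mathrm{RP}$.

\subsubsection{Results for Colorings}

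Deciding $k$-colorability is NP-hard once $\Delta$ exceeds roughly $k+\sqrt{k}$ \cite{EHK}. For triangle-free graphs, hardness can come from the decision problem only when $k=O(\Delta/\log\Delta)$ \cite{Johansson}. The following theorem extends \cite[Theorem 1.1]{GSV} from even $k$ to all $k$, and from triangle-free graphs to every girth.

\begin{theorem}\label{thm:colorings}
For all $3\le k<\Delta$ and all $g$, there is $\eps=\eps(k,\Delta,g)>0$ such that it is NP-hard to approximate the number of $k$-colorings within a factor $2^{\eps n}$ on $\Delta$-regular graphs of girth at least $g$.
\end{theorem}

This holds even if a proper 3-coloring is supplied with the input (Remark~\ref{rem:three}). In the other direction, colorings can be sampled efficiently on graphs of sufficiently large girth when $k\ge\Delta+3$ \cite{CLMM}. On large-girth graphs, the two results leave out only $k\in\{\Delta,\Delta+1,\Delta+2\}$.

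\subsubsection{Results for the Antiferromagnetic Potts Model}

For general $q$, hardness was shown in \cite{GGW} when $\Delta\geq 2Cq\ln q$ and $B<1-Cq\ln q/\Delta$, for an absolute constant $C$. We reach the tree threshold.

\begin{theorem}\label{thm:Potts}
For all $q,\Delta\ge3$, all $0\le B<1-q/\Delta$ and all $g$, there is $\eps=\eps(q,\Delta,B,g)>0$ such that it is NP-hard to approximate the partition function of the $q$-state Potts model within a factor $2^{\eps n}$ on $\Delta$-regular graphs of girth at least $g$.
\end{theorem}

Wu, Xu and Yang \cite{WXY} recently showed that the antiferromagnetic Potts model has non-uniqueness on the $\Delta$-regular tree exactly when $B<1-q/\Delta$ or $(q,B)=(\Delta,0)$. Thus Theorem~\ref{thm:Potts} covers the whole non-uniqueness region except for $\Delta$-colorings, about which we prove nothing. Our proofs do not use \cite{WXY}.

\subsubsection{Results for General Spin Systems}

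A non-negative matrix is \emph{ergodic} if it is irreducible and aperiodic, that is, if all its sufficiently large powers are entrywise positive. Throughout, $p=\Delta/(\Delta-1)$, powers of vectors are taken entrywise, and a \emph{unit vector} is a non-negative vector $x$ with $\|x\|_p=1$.

\begin{definition}\label{def:dominant}
A \emph{dominant phase} is a pair $(\alpha,\beta)=(x^p,y^p)$, where $(x,y)$ maximizes $x^\T\B y$ over pairs of unit vectors. It is \emph{unbalanced} if $\alpha\ne\beta$.
\end{definition}

In \cite{GSV}, dominant phases are defined as the spin frequencies, on the two sides of a random $\Delta$-regular bipartite graph, that maximize the exponential rate $\Psi_1(\alpha,\beta)$ of the expected partition function. For ergodic $\B$ the two definitions agree \cite[Theorem 4.1]{GSV}. We only use Definition~\ref{def:dominant}.

The general criterion \cite[Theorem 1.5]{GSV} gives hardness on triangle-free $\Delta$-regular graphs for ergodic $\B$ under four hypotheses:
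\begin{enumerate}
\item[(i)] $\B$ has one positive and $q-1$ negative eigenvalues;
\item[(ii)] the Hessian of $\Psi_1$ is negative definite at every dominant phase;
\item[(iii)] any two dominant phases are related by an automorphism of $\B$, possibly after exchanging the two sides;
\item[(iv)] every dominant phase is unbalanced.
\end{enumerate}
Our main theorem removes (i), (ii) and (iii).

\begin{theorem}\label{thm:general}
Let $\Delta\ge3$, and let $\B$ be an ergodic interaction matrix all of whose dominant phases are unbalanced. For every $g$ there is $\eps=\eps(\B,\Delta,g)>0$ such that it is NP-hard to approximate $Z_G$ within a factor $2^{\eps n}$ on $\Delta$-regular graphs of girth at least $g$.
\end{theorem}

Neither remaining hypothesis can simply be dropped. The 2-colorings model has only unbalanced dominant phases, but it is periodic and its partition function is trivial to compute. The ferromagnetic Ising model is ergodic and has an $\fpras$ \cite{JS}. Our proof uses compactness and gives no explicit value of $\eps$.

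To apply Theorem~\ref{thm:general} one only has to rule out balanced maximizers, which can often be done by a local computation. We do this for the Potts model with an additional \emph{blank} spin $0$ of activity $\lambda\ge0$. Its matrix is
\begin{equation}\label{eq:blank}
B_{ii}=B,\qquad B_{ij}=1,\qquad B_{0i}=B_{i0}=\lambda^{1/\Delta},\qquad B_{00}=\lambda^{2/\Delta}\qquad(i,j\in[q],\ i\ne j),
\end{equation}
where the blank spin is omitted if $\lambda=0$. For $q\geq 2$ this matrix is ergodic unless $(q,B,\lambda)=(2,0,0)$. The next theorem is proved in Section~\ref{sec:potts}.

\begin{theorem}\label{thm:phases}
Let $q\ge2$, $\Delta\geq3$, $0\le B<1$ and $\lambda\ge0$, with $(q,B,\lambda)\ne(2,0,0)$. If $(1-B)\Delta>q+\ee\lambda$, then every dominant phase of \eqref{eq:blank} is unbalanced.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:colorings} and~\ref{thm:Potts}]
Apply Theorem~\ref{thm:phases} with $\lambda=0$, and then Theorem~\ref{thm:general}.
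\end{proof}

The blank spin gives an application to hypergraphs, where a coloring is proper if no hyperedge is monochromatic. The following was proved in \cite{GGW} for even $q\ge4$, even $K\ge4$ and $\Delta\ge5q^{K/2}$.

\begin{corollary}
Let $q\ge2$, $K\ge3$ and $\Delta\ge\ee\, q^{\lceil K/2\rceil}$. For some $\eps>0$, it is NP-hard to approximate the number of proper $q$-colorings of $K$-uniform hypergraphs of maximum degree $\Delta$ within a factor $2^{\eps n}$.
\end{corollary}

\begin{proof}
We use the construction of \cite{BGGGS,GGW}, with the variant for odd $K$ suggested in \cite{GGW}. Let $k=\lfloor K/2\rfloor$ and $\lambda=q^k-q$. Given a $\Delta$-regular graph $G=(V,E)$, replace every vertex by a block of $k$ vertices and every edge by the union of its two blocks. If $K$ is odd, add a new vertex to each hyperedge. Give a monochromatic block its color as spin, and give any other block the blank spin, which accounts for $\lambda$ colorings of the block. For even $K$, the number of proper colorings is $Z_G$ for the matrix \eqref{eq:blank} with $B=0$. For odd $K$, it is $q^{|E|}Z_G$ with $B=1-1/q$. In both cases $(1-B)\Delta\ge\ee q^k>q+\ee\lambda$, and the hypergraph has $O(|V|)$ vertices.
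\end{proof}

\subsection{Proof Approach}

We keep the plan of \cite{Sly,SS,GSV}: a bipartite gadget carries a phase, and edges between gadgets encode an optimization problem over phases, the ``phase labeling problem'' of \cite{GSV}. We also rely on their insight that the second moment is controlled by the multiplicativity of an induced matrix norm. Both halves of the plan, however, need new arguments.

In \cite{GSV}, hypotheses (ii) and (iii) serve to determine the weight of each phase in the gadget by small subgraph conditioning. We do not determine these weights. We compare second moments under different boundary conditions term by term, so that their unknown asymptotics cancel. This shows that the terminals of a suitable gadget are distributed approximately as \emph{some} mixture of the product measures associated with dominant phases. Passing to a bipartite double cover, as in \cite{SS}, makes the mixture symmetric under exchanging the two sides.

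We are then left with a phase labeling problem over an unknown compact set of phases, and without hypothesis (i). We pass to a minimal set of phases that is closed under exchanging the sides and whose labeling problem reduces to the original one. Minimality lets us pin vertices to prescribed phases. This step adapts to compact domains the use of cores in finite-valued constraint satisfaction \cite{HKP,TZ}. Minimality then forces the cost function to be a metric. Since the cost vanishes to second order on the diagonal, the minimal set must be finite, and a closest pair of its points encodes \textsc{MaxCut}.

\subsection{Paper Outline}

Section~\ref{sec:norms} collects the facts about matrix norms. Section~\ref{sec:second} constructs the gadget, apart from an estimate on short cycles that is deferred to Appendix~\ref{sec:cycles}. Section~\ref{sec:reduction} gives the reduction and proves Theorem~\ref{thm:general}. Section~\ref{sec:potts} proves Theorem~\ref{thm:phases}.

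\section{Dominant Phases and Matrix Norms}\label{sec:norms}

Call a symmetric non-negative matrix $\A$ \emph{normalized} if the maximum of $\|\A x\|_\Delta$ over unit vectors $x$ equals $1$. Scaling $\B$ multiplies $Z_G$ by a known factor and preserves the dominant phases, so in Sections~\ref{sec:norms}--\ref{sec:reduction} we assume that $\B$ is normalized and ergodic. For normalized $\A$ define
\[
\Qc(\A)=\{x\text{ unit}:\|\A x\|_\Delta=1\},\qquad \Pc(\A)=\{z\text{ unit}:z^\T\A z=1\},
\]
and for $x\in\Qc(\A)$ write $\bar x=(\A x)^{\Delta-1}$. The two lemmas of this section are essentially contained in \cite[Sections 3 and 4]{GSV}. We include proofs since we cannot assume that $\A$ is invertible.

\begin{lemma}\label{lem:basic}
Let $\A$ be normalized and ergodic.
\begin{enumerate}
\item For unit vectors $x,y$ we have $x^\T\A y\le1$, with equality iff $x\in\Qc(\A)$ and $y=\bar x$.
\item The map $x\mapsto\bar x$ is an involution of $\Qc(\A)$ whose set of fixed points is $\Pc(\A)$, and $\A\bar x=x^{p-1}$.
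\item $\Qc(\A)$ is a non-empty compact set of entrywise positive vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
H\"older's inequality gives $y^\T\A x\le\|\A x\|_\Delta\le1$, with equality throughout iff $x\in\Qc(\A)$ and $y^p=(\A x)^\Delta$. This is Item~1. Since $x^\T\A y$ is symmetric in $x$ and $y$, it follows that $\bar x\in\Qc(\A)$ and $x=(\A\bar x)^{\Delta-1}$, which gives Item~2. Consequently $x$ has the same support as $\A^2x$, and hence as $\A^{2j}x$ for every $j$. By ergodicity this support is everything. The rest of Item~3 is clear.
\end{proof}

\begin{lemma}\label{lem:tensor}
If $\A$ is normalized and ergodic, then so is $\A\otimes\A$, and
\[
\Qc(\A\otimes\A)=\{x\otimes x':x,x'\in\Qc(\A)\},\qquad \Pc(\A\otimes\A)=\{z\otimes z':z,z'\in\Pc(\A)\}.
\]
\end{lemma}

\begin{proof}
Ergodicity is clear. For the norm we use Bennett's argument \cite{Bennett}. View a unit vector as a matrix $X$, so that its image under $\A\otimes\A$ is $\A Y$ with $Y=X\A$. Let $X_j,Y_j$ denote the rows. With entrywise norms,
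\[
\|\A Y\|_\Delta^p\le\Big\|\sum_jY_j^p\Big\|_{\Delta-1}\le\sum_j\|Y_j^p\|_{\Delta-1}=\sum_j\|Y_j\|_\Delta^p\le\sum_j\|X_j\|_p^p=1.
\]
The first inequality applies the normalization of $\A$ to the columns of $Y$, and the last applies it to the rows of $X$. A product $x\otimes x'$ of unit vectors attains equality iff $x,x'\in\Qc(\A)$. Hence $\A\otimes\A$ is normalized.

If $X\in\Qc(\A\otimes\A)$, then the middle inequality is tight. As $\Delta-1>1$, the non-zero rows of $Y$ are proportional. So $\A Y$ has rank one, and so does its entrywise power $\bar X$. Since $X\mapsto\bar X$ is an involution, every element of $\Qc(\A\otimes\A)$ has rank one, and the first formula follows. The second follows from the first, because the quadratic form of $\A\otimes\A$ at $z\otimes z'$ is $(z^\T\A z)(z'^\T\A z')$.
\end{proof}

Write $\Qc=\Qc(\B)$. The dominant phases are the pairs $(x^p,\bar x^p)$ with $x\in\Qc$, and we refer to the elements of $\Qc$ as \emph{phases}. The hypothesis of Theorem~\ref{thm:general} says that $\bar x\ne x$ for all $x\in\Qc$.

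\section{Second Moment Analysis}\label{sec:second}

\subsection{The Gadget}

An \emph{$(r,g)$-graph} is a simple graph of girth at least $g$ with $r$ distinguished vertices, called terminals. The terminals have degree $\Delta-1$ and pairwise distances at least $g$, and all other vertices have degree $\Delta$. For an $r$-tuple $\eta$ of spins, $Z_G(\eta)$ is the total weight of the configurations that equal $\eta$ on the terminals. For a vector $z$ indexed by spins we write $z^\eta=\prod_{i=1}^rz_{\eta_i}$. The notation $X=\ee^{\pm\delta}Y$ means $\ee^{-\delta}Y\le X\le\ee^\delta Y$.

\begin{remark}\label{rem:join}
Adding a matching of $j$ edges between terminals of an $(r,g)$-graph yields an $(r-2j,g)$-graph. Indeed, any cycle through a new edge, and any path between two unmatched terminals, contains a path of old edges between distinct terminals.
\end{remark}

The goal of this section is the following theorem. Note that the measure $\pi$ does not depend on the number of terminals.

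\begin{theorem}\label{thm:gadget}
There is a Borel probability measure $\pi$ on $\Qc$, invariant under $x\mapsto\bar x$, with the following property. For all $r\geq 1$, $g\geq 3$ and $\delta>0$, there are $c>0$ and a bipartite $(2r,g)$-graph $G$, with terminals $t_1^+,\dots,t_r^+,t_1^-,\dots,t_r^-$, such that
\begin{equation}\label{eq:gadget}
Z_G(\eta^+,\eta^-)=\ee^{\pm\delta}\,c\int x^{\eta^+}\,\bar x^{\eta^-}\,d\pi(x)\qquad\text{for all }\eta^+,\eta^-\in[q]^r.
\end{equation}
\end{theorem}

We deduce it from a statement about graphs that need not be bipartite.

\begin{lemma}\label{lem:mixture}
Consider a spin system whose matrix $\A$ is normalized and ergodic, with $\Pc(\A)\ne\emptyset$. For all even $r\ge2$, all $g\geq3$ and all $\delta>0$, there are an $(r,g)$-graph $G$ and a non-zero finitely supported measure $\nu$ on $\Pc(\A)$ such that $Z_G(\eta)=\ee^{\pm\delta}\int z^\eta\,d\nu(z)$ for all $\eta$.
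\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gadget}]
Define a symmetric matrix $\A$, indexed by $[q]^2$, by $A_{(i,j),(k,l)}=B_{il}B_{jk}$. This is $\B\otimes\B$ composed with the exchange of the two coordinates, and $\A^2=\B^2\otimes\B^2$. By Lemma~\ref{lem:tensor}, $\A$ is normalized and ergodic, and $\Qc(\A)=\Qc(\B\otimes\B)$. Since $(x\otimes y)^\T\A(x\otimes y)=(x^\T\B y)^2$, we obtain
\[
\Pc(\A)=\{x\otimes\bar x:x\in\Qc\}.
\]

For even $R\ge4$, apply Lemma~\ref{lem:mixture} to $\A$ with $r=g=R$ and $\delta=1/R$. Let $G_R$ be the bipartite double cover of the resulting graph: it has vertices $v^+,v^-$ for each vertex $v$, and edges $u^+v^-,u^-v^+$ for each edge $uv$. A cycle of $G_R$, or a path from $t_i^+$ to $t_i^-$, projects to a closed walk that contains a cycle. Hence $G_R$ is a $(2R,R)$-graph.

Configurations for $\B$ on the cover correspond to configurations for $\A$ on the base graph, with the same weights. So $G_R$ satisfies \eqref{eq:gadget} with $\delta=1/R$, for some constant $c_R$ and some probability measure $\pi_R$ on $\Qc$. Exchanging the two sides is an automorphism of $G_R$, so $Z_{G_R}(\eta^+,\eta^-)=Z_{G_R}(\eta^-,\eta^+)$. We may therefore average $\pi_R$ with its image under $x\mapsto\bar x$, and assume that it is invariant.

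As $\Qc$ is compact, a subsequence of $(\pi_R)$ converges weakly to an invariant probability measure $\pi$. Given $r,g,\delta$, take a large $R$ in this subsequence and add to $G_R$ the edges $t_i^+t_i^-$ for $r<i\le R$. By Remark~\ref{rem:join} we get a bipartite $(2r,g)$-graph. Summing over the spins at the ends of a new edge contributes the factor $x^\T\B\bar x=1$ inside the integral, so this graph satisfies \eqref{eq:gadget} with $\pi_R$ and $1/R$ in place of $\pi$ and $\delta$. The $q^{2r}$ integrals with respect to $\pi_R$ converge to those with respect to $\pi$, which are positive. The theorem follows.
\end{proof}

In the rest of the section we prove Lemma~\ref{lem:mixture}. Constants in $O(\cdot)$ depend only on $\A,\Delta,r,g$.

\subsection{Expressions for the Second Moment}

Let $n$ be large and even. Take $n$ \emph{inner} vertices with $\Delta$ half-edges each and $r$ terminals with $\Delta-1$ half-edges each. Let $G$ be the multigraph given by a uniformly random pairing of the $N=\Delta n+(\Delta-1)r$ half-edges. A loop at a vertex of spin $i$ has weight $A_{ii}$.

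A pair of configurations for $\A$ is a single configuration for $\Cb=\A\otimes\A$, whose spins we denote by $s,t$. Let $\Ec$ be the set of unordered pairs $st$ with $C_{st}>0$, where $s=t$ is allowed. For $f\in\Z^\Ec$ put $(\partial f)_s=2f_{ss}+\sum_{t\ne s}f_{st}$, with $f=0$ outside $\Ec$. We will use that
\begin{equation}\label{eq:lattice}
\text{every integer vector with even sum equals $\partial f$ for some $f\in\Z^\Ec$.}
\end{equation}
Indeed, by ergodicity any $s$ and $t$ are joined by a walk of odd length in $\Ec$. Alternating signs along this walk give an $f$ for which $\partial f$ is the sum of the indicator vectors of $s$ and $t$. Such sums generate all integer vectors with even sum.

The \emph{profile} of a configuration of positive weight for $\Cb$ is the triple $(\xi,a,m)$, where $\xi$ lists the spins of the terminals, $a_s$ counts the inner vertices of spin $s$, and $m_{st}$ counts the edges of type $st\in\Ec$. If $b_s(\xi)$ is the number of occurrences of $s$ in $\xi$, then the possible profiles are those with $a,m$ non-negative and integral, $\sum_s a_s=n$, and
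\[
\partial m=h,\qquad\text{where } h:=\Delta a+(\Delta-1)b(\xi).
\]
By counting configurations and then pairings, the expected total weight of the configurations with a given profile is
\begin{equation}\label{eq:W}
W(\xi,a,m)=\frac{n!}{\prod_sa_s!}\cdot\frac{\prod_sh_s!}{(N-1)!!}\cdot\prod_s2^{-m_{ss}}\prod_{st\in\Ec}\frac{C_{st}^{m_{st}}}{m_{st}!}.
\end{equation}

To a profile we associate the symmetric probability matrix $\mu$ with $\mu_{st}=m_{st}/N$ for $s\ne t$ and $\mu_{ss}=2m_{ss}/N$. For $y\in\Pc(\Cb)$ let $\mu^y_{st}=C_{st}y_sy_t$. By Lemma~\ref{lem:basic}, $\mu^y$ is a probability matrix with marginal $y^p$. Put $\Mc=\{\mu^y:y\in\Pc(\Cb)\}$, which is non-empty by Lemma~\ref{lem:tensor}. A profile is \emph{$\theta$-typical} if its matrix $\mu$ is entrywise within $\theta$ of a point of $\Mc$. Note that the entries of the vectors in $\Pc(\A)$ and $\Pc(\Cb)$ are bounded away from zero, by Lemma~\ref{lem:basic}.

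\begin{lemma}\label{lem:typical}
For every $\xi$ we have $\sum_{a,m}W(\xi,a,m)\ge\ee^{-o(n)}$. For every fixed $\theta>0$, the sum of $W$ over the profiles that are not $\theta$-typical is exponentially small in $n$.
\end{lemma}

\begin{proof}
Given $\mu$, let $y$ be the unit vector with $y_s^p=\sum_t\mu_{st}$. Since $h/N=y^p$ and $a/n=y^p+O(1/n)$, Stirling's formula turns \eqref{eq:W} into
\[
\ln W=\frac N2\Upsilon(\mu)+O(\log n),\qquad \Upsilon(\mu):=\sum_{s,t}\mu_{st}\ln\frac{C_{st}y_sy_t}{\mu_{st}},
\]
where terms with $\mu_{st}=0$ vanish. The function $\Upsilon$ is continuous on the compact set of symmetric probability matrices supported on $\Ec$. By Jensen's inequality, $\Upsilon(\mu)\le\ln(y^\T\Cb y)\le0$, with equality throughout iff $\mu\in\Mc$. There are polynomially many profiles, so the second assertion follows.

For the first, fix $y\in\Pc(\Cb)$. Choose $a=ny^p+O(1)$ with sum $n$, and obtain $m^0$ by rounding the edge counts prescribed by $\mu^y$. The vector $h-\partial m^0$ is bounded and has even sum, so by \eqref{eq:lattice} it equals $\partial f$ for a bounded $f$. All entries of $m^0$ are of order $n$. Thus $(\xi,a,m^0+f)$ is a profile, and its matrix tends to $\mu^y$.
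\end{proof}

\subsection{Changing the Spins of the Terminals}

Without information on the Hessian of $\Upsilon$ we cannot evaluate sums of $W$ asymptotically. The next lemma allows us to compare them instead.

\begin{lemma}\label{lem:ratio}
Given $\xi,\xi'$, fix $f\in\Z^\Ec$ with $\partial f=(\Delta-1)(b(\xi')-b(\xi))$. Let $\theta$ be sufficiently small and $n$ sufficiently large. If the matrix of a profile $(\xi,a,m)$ is within $\theta$ of $\mu^y$, where $y\in\Pc(\Cb)$, then $(\xi',a,m+f)$ is a profile, and
\[
\frac{W(\xi',a,m+f)}{W(\xi,a,m)}=\big(1+O(\theta+1/n)\big)\frac{y^{\xi'}}{y^{\xi}}.
\]
\end{lemma}

\begin{proof}
The vector $f$ exists by \eqref{eq:lattice}, and both $f$ and $\partial f$ have sum zero. Up to factors $1+O(\theta)$, we have $h_s=Ny_s^p$, $2m_{ss}=NC_{ss}y_s^2$, and $m_{st}=NC_{st}y_sy_t$ for $s\ne t$. In particular $m+f\ge0$. By \eqref{eq:W}, up to a factor $1+O(\theta+1/n)$ the ratio equals
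\[
\prod_s(Ny_s^p)^{(\partial f)_s}\prod_{st\in\Ec}(Ny_sy_t)^{-f_{st}}=\prod_sy_s^{(p-1)(\partial f)_s}=\prod_sy_s^{b_s(\xi')-b_s(\xi)}.\qedhere
\]
\end{proof}

Fix a reference assignment $\eta^\circ$ of spins of $\A$ to the terminals. For a configuration $\sigma$ for $\A$, let $\zeta(\sigma)$ be a point $z\in\Pc(\A)$ for which $z^p$ is closest to the vector of spin frequencies of $\sigma$ on the inner vertices. Ties are broken so that $\zeta(\sigma)$ depends only on these frequencies. Define
\[
Y_G(\eta)=\sum_{\sigma}w_G(\sigma)\,\frac{\zeta(\sigma)^\eta}{\zeta(\sigma)^{\eta^\circ}},
\]
where the sum is over the $\sigma$ that equal $\eta^\circ$ on the terminals. By construction $Y_G(\eta)=\int z^\eta\,d\nu_G(z)$, for a finitely supported measure $\nu_G$ on $\Pc(\A)$ that does not depend on $\eta$.

\begin{lemma}\label{lem:L2}
For every $\eta$ we have $\E\big[(Z_G(\eta)-Y_G(\eta))^2\big]=o\big(\E[Z_G(\eta^\circ)^2]\big)$.
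\end{lemma}

\begin{proof}
The vector $a$ determines the frequencies of both configurations in a pair. Let $\rho(a)$ and $\rho'(a)$ be the values of $\zeta^\eta/\zeta^{\eta^\circ}$ for the first and the second configuration. They lie between two positive constants. We have
\begin{align*}
\E[Y_G(\eta)^2]&=\sum_{a,m}W\big((\eta^\circ,\eta^\circ),a,m\big)\,\rho(a)\rho'(a)=:S_n,\\
\E[Z_G(\eta)Y_G(\eta)]&=\sum_{a,m}W\big((\eta,\eta^\circ),a,m\big)\,\rho'(a),\\
\E[Z_G(\eta)^2]&=\sum_{a,m}W\big((\eta,\eta),a,m\big).
\end{align*}
Fix a small $\theta>0$ and consider a $\theta$-typical profile in the first sum, with matrix close to $\mu^y$. By Lemma~\ref{lem:tensor}, $y=z\otimes z'$ with $z,z'\in\Pc(\A)$. The two frequency vectors are then within $O(\theta+1/n)$ of $z^p$ and $z'^p$. Hence, up to factors $1+O(\theta+1/n)$,
\[
\rho(a)=\frac{z^\eta}{z^{\eta^\circ}}=\frac{y^{(\eta,\eta^\circ)}}{y^{(\eta^\circ,\eta^\circ)}},\qquad
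\rho(a)\rho'(a)=\frac{y^{(\eta,\eta)}}{y^{(\eta^\circ,\eta^\circ)}}.
\]
By Lemma~\ref{lem:ratio}, a fixed shift $m\mapsto m+f$ maps the $\theta$-typical terms of the first sum injectively to terms of the second sum, changing each by a factor $1+O(\theta+1/n)$. For large $n$, the image contains all $(\theta/2)$-typical terms of the second sum. The same holds for the third sum, with another shift.

By Lemma~\ref{lem:typical}, the unmatched terms have exponentially small total, whereas $S_n\ge\ee^{-o(n)}$. So all three sums equal $(1+O(\theta)+o(1))S_n$. Since $\theta$ is arbitrary, they equal $(1+o(1))S_n$. Expanding the square and using $S_n=O(\E[Z_G(\eta^\circ)^2])$ gives the lemma.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:mixture}}

It remains to see that $(r,g)$-graphs carry a constant fraction of the second moment. The following lemma is proved in Appendix~\ref{sec:cycles}.

\begin{lemma}\label{lem:girth}
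Let $\mathcal G$ be the event that $G$ is an $(r,g)$-graph. There is $c_0>0$ such that $\E[Z_G(\eta^\circ)^2\mathbf 1_{\mathcal G}]\ge c_0\,\E[Z_G(\eta^\circ)^2]$ for all large even $n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mixture}]
Let $\gamma>0$. By Lemmas~\ref{lem:typical}, \ref{lem:L2} and~\ref{lem:girth}, for large even $n$ the random variable
\[
\gamma^2Z_G(\eta^\circ)^2\mathbf 1_{\mathcal G}-\sum_\eta\big(Z_G(\eta)-Y_G(\eta)\big)^2
\]
has positive expectation. Hence some $(r,g)$-graph $G$ has $Z_G(\eta^\circ)>0$ and $|Z_G(\eta)-Y_G(\eta)|\le\gamma Z_G(\eta^\circ)$ for all $\eta$. Since $Z_G(\eta^\circ)=O(Y_G(\eta))$, we get $Z_G(\eta)=(1+O(\gamma))Y_G(\eta)$. Take $\gamma$ small and $\nu=\nu_G$.
\end{proof}

\section{General Reduction}\label{sec:reduction}

Throughout this section $\B$ satisfies the hypotheses of Theorem~\ref{thm:general}, and distances between phases are measured in the $\ell_1$ norm.

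\subsection{The Phase Labeling Problem}

For $x,y\in\Qc$ define
\[
d(x,y)=-\ln(x^\T\B\bar y)-\ln(\bar x^\T\B y).
\]
By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:d}
d(x,y)=d(y,x)=d(\bar x,\bar y)\ge0,\qquad d(x,y)=0\iff x=y.
\end{equation}
The functions $d(x,y)$ and $d(x,\bar y)$ extend smoothly to positive vectors. We can therefore fix $L\geq1$ such that, on $\Qc\times\Qc$, both are at most $L$ and $L$-Lipschitz in each argument.

For a non-empty compact set $F\subseteq\Qc$, we use the following variant of the phase labeling problem of \cite{GSV}.

\medskip
\noindent\textsc{Phase Labeling Problem} $\PL(F)$:\\
INPUT: a multigraph $H=(V,E)$, possibly with loops, whose edges are partitioned into positive edges $E_+$ and negative edges $E_-$.\\
OUTPUT: $\opt_F(H)$, the minimum over all labelings $\mathbf x=(x_v)_{v\in V}\in F^V$ of
\[
\cost_H(\mathbf x)=\sum_{uv\in E_+}d(x_u,x_v)+\sum_{uv\in E_-}d(x_u,\bar x_v).
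\]

Write $|H|$ for the number of edges. An \emph{$\eps$-approximation} is a number within $\eps|H|$ of the optimum. Moving every label by at most $\gamma$ changes the cost by at most $2L\gamma|H|$. We call $F$ \emph{invariant} if it is non-empty, compact, and closed under $x\mapsto\bar x$.

\begin{lemma}\label{lem:hard}
For every invariant $S\subseteq\Qc$ there is $\eps>0$ such that $\eps$-approximating $\PL(S)$ is NP-hard.
\end{lemma}

\begin{lemma}\label{lem:connect}
Let $S$ be the support of the measure $\pi$ of Theorem~\ref{thm:gadget}. For all $g$ and $\eps>0$ there is $\eps'>0$ such that $\PL(S)$ can be $\eps$-approximated in polynomial time, given an oracle that approximates $Z_G$ within a factor $2^{\eps'n}$ on $\Delta$-regular graphs of girth at least $g$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The support of $\pi$ is invariant. Combine Lemmas~\ref{lem:hard} and~\ref{lem:connect}.
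\end{proof}

For two labeling problems, write $\Pi\preceq\Pi'$ if for every $\eps>0$ there are $\eps'>0$ and a polynomial-time algorithm that $\eps$-approximates $\Pi$ using an oracle that $\eps'$-approximates $\Pi'$. This relation is transitive. The algorithm may depend on $\eps$ arbitrarily. In particular, finitely many graphs, and rational approximations to finitely many real constants, may be built into it.

We will repeatedly use the following fact. If $\phi,\psi$ are continuous functions on a compact space and $\psi\ge0$, then
\begin{equation}\label{eq:penalty}
\phi<0\text{ on }\{\psi=0\}\quad\Longrightarrow\quad\phi<M\psi\text{ everywhere, for some positive integer }M.
\end{equation}
This holds because the open sets $\{\phi<M\psi\}$ increase with $M$ and cover the space.

\subsection{From \textsc{MaxCut} to Phase Labeling}

In this section we prove Lemma~\ref{lem:hard}.

\subsubsection{A minimal set of phases}

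Let $\mathcal F$ be the family of invariant sets $F\subseteq S$ with $\PL(F)\preceq\PL(S)$. It contains $S$.

\begin{lemma}
The family $\mathcal F$ has a member that is minimal under inclusion.
\end{lemma}

\begin{proof}
Let $F_\infty$ be the intersection of a non-empty chain in $\mathcal F$. By compactness, $F_\infty$ is invariant, and for every $\gamma>0$ some member $F'$ of the chain lies in the $\gamma$-neighborhood of $F_\infty$. For this member and every $H$,
\[
\opt_{F'}(H)\le\opt_{F_\infty}(H)\le\opt_{F'}(H)+2L\gamma|H|.
\]
With $\gamma=\eps/(4L)$, an $(\eps/2)$-approximation for $\PL(F')$ is therefore an $\eps$-approximation for $\PL(F_\infty)$. So $F_\infty\in\mathcal F$, and Zorn's lemma applies.
\end{proof}

Fix a minimal $F\in\mathcal F$ for the rest of the proof of Lemma~\ref{lem:hard}.

\subsubsection{Pinning vertices}

For $z_1,\dots,z_s\in F$, let $\PL(F;z_1,\dots,z_s)$ be the version of $\PL(F)$ in which the input has $s$ \emph{pinned} vertices, the $j$-th of which must receive the label $z_j$.

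\begin{lemma}\label{lem:pin}
For all $z_1,\dots,z_s\in F$ we have $\PL(F;z_1,\dots,z_s)\preceq\PL(F)$.
\end{lemma}

\begin{proof}
Fix $\gamma>0$. We first construct an instance $H_0$ such that each of its optimal labelings uses, for every $j$, a label within $\gamma$ of $z_j$. The set
\[
F_j=\{x\in F:\|x-z_j\|_1\ge\gamma\text{ and }\|\bar x-z_j\|_1\ge\gamma\}
\]
is a proper subset of $F$, and it is either empty or invariant. If it is invariant, then $F_j\notin\mathcal F$ by minimality, so some instance $H_j$ has $\opt_{F_j}(H_j)>\opt_F(H_j)$. If it is empty, let $H_j$ be a single vertex. In both cases, every optimal labeling of $H_j$ over $F$ uses a label outside $F_j$. Attach a pendant negative edge to each vertex of $H_j$. By \eqref{eq:d} the optimum does not change, and an optimal labeling that uses $x$ on $H_j$ must use $\bar x$ on the pendant vertex. Let $H_0$ be the disjoint union of these instances over $j$, and let $U$ be its vertex set.

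Different optimal labelings of $H_0$ may interact differently with the rest of an instance, so we next break ties among them. For an instance $J$ with at least one edge whose vertex set contains $U$, define
\[
f_J(\rho)=\frac1{|J|}\min\{\cost_J(\mathbf x):\mathbf x\text{ is a labeling over $F$ that equals $\rho$ on }U\},\qquad\rho\in F^U.
\]
These functions take values in $[0,L]$ and are $2L$-Lipschitz for the metric $\max_{u}\|\rho_u-\rho'_u\|_1$. By the Arzel\`a--Ascoli theorem, there are $J_1,\dots,J_T$ such that every $f_J$ is uniformly within $\gamma$ of some $f_{J_t}$. Put $\phi_0=\cost_{H_0}$, and $\phi_t=|J_t|f_{J_t}$ for $1\le t\le T$. Let $\Omega_{-1}=F^U$, and let $\Omega_t$ be the set of minimizers of $\phi_t$ on $\Omega_{t-1}$. These sets are non-empty and compact.

Fix $\rho^*\in\Omega_T$, and choose $u_1,\dots,u_s\in U$ with $\|\rho^*_{u_j}-z_j\|_1<\gamma$. Let $\Nc$ be the open $\gamma$-neighborhood of $\Omega_T$ in $F^U$. Every $f_{J_t}$ is constant on $\Omega_T$, so
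\begin{equation}\label{eq:osc}
|f_J(\rho)-f_J(\rho^*)|\le(2+2L)\gamma\qquad\text{for all $J$ and all }\rho\in\Nc.
\end{equation}

We claim that, for $t=T+1,T,\dots,0$, there is a non-negative integer combination $\Phi_t$ of $\phi_t,\dots,\phi_T$ with $\Phi_t>\Phi_t(\rho^*)$ on $\Omega_{t-1}\setminus\Nc$. For $t=T+1$ this set is empty, and we take $\Phi_{T+1}=0$. Given $\Phi_{t+1}$, apply \eqref{eq:penalty} on $\Omega_{t-1}\setminus\Nc$ with $\phi=\Phi_{t+1}(\rho^*)-\Phi_{t+1}$ and $\psi=\phi_t-\phi_t(\rho^*)$, and put $\Phi_t=\Phi_{t+1}+M\phi_t$. This proves the claim. By compactness, some integer multiple $\Phi$ of $\Phi_0$ satisfies
\begin{equation}\label{eq:outside}
\Phi\ge\Phi(\rho^*)+L\qquad\text{outside }\Nc.
\end{equation}
Gluing copies of $H_0,J_1,\dots,J_T$ along $U$ gives a fixed instance $H^*$ whose minimum cost, given the labels $\rho$ on $U$, is $\Phi(\rho)$.

Now let $H$ be an input of the pinned problem, with $|H|\geq1$. Form $J$ by adding the vertices $U$ and identifying the $j$-th pinned vertex with $u_j$. Form $H'$ by gluing $J$ and $|H|$ copies of $H^*$ along $U$. Then $\opt_F(H')=|H|\min_\rho(f_J(\rho)+\Phi(\rho))$. By \eqref{eq:outside} and $0\le f_J\le L$, both $\Phi$ and $f_J+\Phi$ attain their minima in $\Nc$. Hence \eqref{eq:osc} gives
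\[
\Big|\opt_F(H')-|H|\min\Phi-|H|f_J(\rho^*)\Big|\le(2+2L)\gamma|H|.
\]
By the choice of the $u_j$, the number $|H|f_J(\rho^*)$ is within $2L\gamma|H|$ of the pinned optimum of $H$. Finally, $\min\Phi$ is a constant and $|H'|=(1+|H^*|)|H|$. Choosing first $\gamma$ and then the accuracy of the oracle small enough completes the proof.
\end{proof}

Call $V:F\to\R$ a \emph{potential} if there is a fixed instance, with some vertices pinned to elements of $F$ and one further distinguished vertex, such that $V(x)$ is its minimum cost over $F$ when the distinguished vertex has label $x$. Potentials are continuous, and sums of potentials are potentials. If $V$ is a potential then so is $x\mapsto V(\bar x)$: change the signs of the non-loop edges at the distinguished vertex and use \eqref{eq:d}.

\begin{lemma}\label{lem:restrict}
If $F'\subseteq F$ is the set of minimizers of a potential $V$, then $\PL(F')\preceq\PL(F)$.
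\end{lemma}

\begin{proof}
Fix $\gamma>0$. By \eqref{eq:penalty} there is $M$ with
\[
L\cdot\mathrm{dist}(x,F')\le\gamma+M\big(V(x)-\min V\big)\qquad\text{for all }x\in F.
\]
Given $H$, attach to each vertex $v$ a total of $M\deg(v)$ copies of the instance that defines $V$, with all copies sharing their pinned vertices. The resulting pinned instance has $O_\gamma(|H|)$ edges. Its optimum, minus $2M|H|\min V$, equals the minimum over labelings $\mathbf x$ over $F$ of
\[
\cost_H(\mathbf x)+M\sum_v\deg(v)\big(V(x_v)-\min V\big).
\]
This minimum is at most $\opt_{F'}(H)$. Moving each label to a nearest point of $F'$ shows that it is at least $\opt_{F'}(H)-2\gamma|H|$. Now apply Lemma~\ref{lem:pin}.
\end{proof}

\subsubsection{The structure of the minimal set}

\begin{lemma}\label{lem:metric}
There is a constant $d_0$ such that, for all $x,y,z\in F$,
\[
d(x,z)+d(\bar x,z)=d_0\qquad\text{and}\qquad d(x,z)\le d(x,y)+d(y,z).
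\]
\end{lemma}

\begin{proof}
Let $V$ be a potential. The minimizers of the potential $V(x)+V(\bar x)$ form an invariant subset of $F$, which belongs to $\mathcal F$ by Lemma~\ref{lem:restrict}. By minimality this subset is $F$. In other words,
\begin{equation}\label{eq:constant}
V(x)+V(\bar x)\text{ does not depend on }x\in F.
\end{equation}
Taking $V=d(\cdot,z)$ gives $d(x,z)+d(\bar x,z)=d(\bar z,z)$. By \eqref{eq:d} the left side is symmetric in $x$ and $z$. Hence $d(\bar z,z)$ has the same value $d_0$ for all $z\in F$, which proves the identity.

Next take $V(x)=\min_{y\in F}\,(d(x,y)+d(y,z))$, the potential of a path with two positive edges. We have $V(z)=0$, and $V(\bar z)=d_0$ by the identity. So \eqref{eq:constant} yields
\[
V(x)+V(\bar x)=d_0=d(x,z)+d(\bar x,z).
\]
The choice $y=z$ shows that $V\le d(\cdot,z)$ on $F$. Therefore $V(x)=d(x,z)$, which is the triangle inequality.
\end{proof}

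\begin{lemma}\label{lem:finite}
The set $F$ is finite.
\end{lemma}

\begin{proof}
Represent a phase $x$ by $\theta=(p\ln x_i)_{i\in[q]}$. Let $\Lambda(\theta)=\ln\sum_i\ee^{\theta_i}$, so that $\Lambda=0$ on $F$, and let $\tau=1/\Delta$. Since $\B\bar x=x^{p-1}$, in these coordinates
\[
d(\theta,\theta')=-\Lambda\big((1-\tau)\theta+\tau\theta'\big)-\Lambda\big(\tau\theta+(1-\tau)\theta'\big).
\]
The right side is smooth on $\R^q\times\R^q$.

Suppose that $F$ is infinite. By compactness there are $\theta,\theta^{(1)},\theta^{(2)},\ldots\in F$ with $\theta^{(j)}=\theta+h_j(u+o(1))$, where $h_j>0$, $h_j\to0$ and $u\ne0$. Since $\Lambda$ vanishes on $F$, we have $u\cdot\nabla\Lambda(\theta)=\sum_i\ee^{\theta_i}u_i=0$. The derivative of $d(\cdot,\theta')$ at $\theta$ in the direction $u$ is
\[
\psi(\theta')=-(1-\tau)\,u\cdot\nabla\Lambda\big((1-\tau)\theta+\tau\theta'\big)-\tau\,u\cdot\nabla\Lambda\big(\tau\theta+(1-\tau)\theta'\big).
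\]
Thus $\psi(\theta)=0$, and so $d(\theta^{(j)},\theta)=o(h_j)$. For fixed $\theta'\in F$, the triangle inequality gives
\[
0\le d(\theta,\theta^{(j)})+d(\theta^{(j)},\theta')-d(\theta,\theta')=h_j\psi(\theta')+o(h_j).
\]
Hence $\psi\ge0$ on $F$. On the other hand, $u^\T\nabla^2\Lambda(\theta)u=\sum_i\ee^{\theta_i}u_i^2>0$, and therefore
\[
\psi(\theta^{(j)})=-2\tau(1-\tau)\,h_j\sum_i\ee^{\theta_i}u_i^2+o(h_j)
\]
is negative for large $j$. This is a contradiction.
\end{proof}

\subsubsection{The reduction}

\begin{proof}[Proof of Lemma~\ref{lem:hard}]
The set $F$ is invariant and $\bar x\ne x$ for every phase $x$, so $|F|\ge2$. By Lemma~\ref{lem:finite}, we can choose distinct $a,b\in F$ that minimize $d(a,b)$. The potential $d(x,a)+d(x,b)$ equals $d(a,b)>0$ on $\{a,b\}$, and is at least $2d(a,b)$ elsewhere on $F$. By Lemma~\ref{lem:restrict},
\[
\PL(\{a,b\})\preceq\PL(F)\preceq\PL(S).
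\]
Given a graph $H$, declare all its edges negative. By Lemma~\ref{lem:metric}, an edge $uv$ costs $d_0-d(x_u,x_v)$, so
\[
\opt_{\{a,b\}}(H)=d_0|H|-d(a,b)\cdot\textsc{MaxCut}(H).
\]
It is NP-hard to approximate $\textsc{MaxCut}(H)$ within any factor less than $17/16$ \cite{Hastad}. Since $\textsc{MaxCut}(H)\ge|H|/2$, it is also NP-hard to approximate it with additive error $|H|/100$. The lemma follows.
\end{proof}

\subsection{From Phase Labeling to the Partition Function}

\begin{proof}[Proof of Lemma~\ref{lem:connect}]
We first reduce to loopless instances of bounded degree, by the expander replacement of \cite{PY}. There is a constant $D_0$ such that, for every $m$, one can construct in time polynomial in $m$ a loopless multigraph on $m$ vertices, of maximum degree at most $D_0$, in which every vertex set $U$ has at least $\min(|U|,m-|U|)$ outgoing edges. (Take the expanders in, e.g., \cite{Dinur}, and repeat each edge a constant number of times.) If the vertices carry real numbers $a_i$ with median $a^*$, integrating this bound over the sets $\{i:a_i>t\}$ gives
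\begin{equation}\label{eq:poincare}
\sum_i|a_i-a^*|\le\sum_{\text{edges }ij}|a_i-a_j|.
\end{equation}

Fix $\gamma>0$. By \eqref{eq:d} and \eqref{eq:penalty}, there is $M$ with $2L\|x-y\|_1\le\gamma+Md(x,y)$ for all $x,y\in S$. Given $H$, split each vertex $v$ into a cloud of $\deg(v)$ vertices, one for each incident edge end. Place an expander on each cloud, and replace every expander edge by $M$ parallel positive edges. The resulting instance $H'$ has no loops, has maximum degree at most $D=MD_0+1$, and satisfies $|H'|\le D|H|$ and $\opt_S(H')\le\opt_S(H)$.

Conversely, take a labeling of $H'$. In each cloud, replace all labels by the label in the cloud that is closest to the coordinatewise median. By \eqref{eq:poincare}, the total distance moved is at most $2\sum_{ij}\|x_i-x_j\|_1$, where the sum is over the at most $D_0|H|$ expander edges. So the cost of the original edges rises by at most $\sum_{ij}(\gamma+Md(x_i,x_j))$, while the cost of the new edges drops from $\sum_{ij}Md(x_i,x_j)$ to zero. Therefore $\opt_S(H)\le\opt_S(H')+\gamma D_0|H|$.

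It thus suffices to prove the lemma for loopless instances $H$ of maximum degree at most $D$, where $D$ is an arbitrary constant. Discard isolated vertices, so that $H$ has $m\le2|H|$ vertices. Let $\ell$ be a large integer. Take the gadget of Theorem~\ref{thm:gadget} with $r=\ell D$ and $\delta=1$, and let $n_0$ be its number of vertices. Call a pair $(t_i^+,t_i^-)$ a \emph{port}.

Take a copy of the gadget for every vertex of $H$. For each edge $uv$ of $H$, match $\ell$ unused ports of the copy at $u$ with $\ell$ unused ports of the copy at $v$. Join each pair of matched ports by two edges: between terminals of opposite signs if $uv$ is positive, and between terminals of equal signs if $uv$ is negative. Finally, join the two terminals of each remaining port. By Remark~\ref{rem:join}, the resulting graph $G_H$ is $\Delta$-regular and has girth at least $g$.

Substitute \eqref{eq:gadget} for each copy, with integration variable $x_v$ for the copy at $v$, and sum over the spins of all terminals. A pair of matched ports contributes
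\[
(x_u^\T\B\bar x_v)(\bar x_u^\T\B x_v)=\ee^{-d(x_u,x_v)}\qquad\text{or}\qquad(x_u^\T\B x_v)(\bar x_u^\T\B\bar x_v)=\ee^{-d(x_u,\bar x_v)},
\]
for a positive or a negative edge respectively. A remaining port contributes $x_v^\T\B\bar x_v=1$. Hence
\[
Z_{G_H}=\ee^{\pm m}\,c^m\int\ee^{-\ell\,\cost_H(\mathbf x)}\,d\pi^{\otimes m}(\mathbf x).
\]
The integral is at most $\exp(-\ell\,\opt_S(H))$. For a lower bound, fix $\gamma'>0$. Since $S$ is the support of $\pi$ and is compact, there is $\beta>0$ such that every ball of radius $\gamma'$ centered in $S$ has measure at least $\beta$. The number $\beta$ does not depend on $\ell$, because $\pi$ does not. Integrating only over the balls around an optimal labeling shows that the integral is at least $\beta^m\exp(-\ell\,\opt_S(H)-2L\gamma'\ell|H|)$.

Let $\eps'=1/n_0$, and let $\widehat Z$ approximate $Z_{G_H}$ within a factor $2^{\eps'n_0m}=2^m$. Then
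\[
\Big|\frac{m\ln c-\ln\widehat Z}{\ell}-\opt_S(H)\Big|\le2L\gamma'|H|+\frac{2|H|}{\ell}\Big(2+\ln\frac1\beta\Big).
\]
The right side is below $\eps|H|$ if we first take $\gamma'$ small and then $\ell$ large.
\end{proof}

\begin{remark}\label{rem:three}
Every graph $G_H$ has $Z_{G_H}>0$. It also has an explicit proper 3-coloring: color each gadget with two colors, and give a third color to one end of each added edge.
\end{remark}

\section{Dominant Phases for the Potts Model and Colorings}\label{sec:potts}

In this section we prove Theorem~\ref{thm:phases}. We use a second-order condition that any balanced dominant phase must satisfy. It is a form of the stability condition for fixpoints of the tree recursions in \cite[Section 4]{GSV}, and the case $\lambda=0$ of the computation below appears in \cite[Section 7]{GSV}. The matrix $\B$ is no longer assumed to be normalized.

\begin{lemma}\label{lem:stable}
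Let $\B$ be ergodic and let $(x^p,x^p)$ be a dominant phase. Then $x$ is positive and proportional to $(\B x)^{\Delta-1}$, and every $v$ with $v^\T\B x=0$ satisfies
\[
-v^\T\B v\le\frac1{\Delta-1}\sum_i\frac{(\B x)_i}{x_i}\,v_i^2.
\]
\end{lemma}

\begin{proof}
The assertions are unaffected by scaling $\B$, so we may normalize it. By Lemma~\ref{lem:basic}, $x$ is positive and $\B x=x^{p-1}$. For small $s$,
\[
1-s^2v^\T\B v=(x+sv)^\T\B(x-sv)\le\|x+sv\|_p\|x-sv\|_p=1+(p-1)s^2\sum_ix_i^{p-2}v_i^2+O(s^3),
\]
where the expansion uses $\sum_ix_i^{p-1}v_i=0$. Compare the coefficients of $s^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phases}]
Suppose that $(x^p,x^p)$ is a dominant phase of \eqref{eq:blank}, and put $\kappa=1-B$. The conclusions of Lemma~\ref{lem:stable} are unaffected by scaling $x$. Scale it so that $\lambda^{1/\Delta}x_0+\sum_{i=1}^qx_i=1$, where the first term is absent if $\lambda=0$. Then $(\B x)_0=\lambda^{1/\Delta}$ and $(\B x)_i=1-\kappa x_i$ for $i\in[q]$. Hence, for some $c>0$,
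\[
\lambda^{1/\Delta}x_0=c\lambda,\qquad x_i=c(1-\kappa x_i)^{\Delta-1}\quad(i\in[q]).
\]
In the second equation the left side increases and the right side decreases with $x_i\in[0,1]$. So $x_1,\dots,x_q$ have a common value $u$, and the scaling of $x$ reads
\[
\frac1u=q+\lambda(1-\kappa u)^{-(\Delta-1)}.
\]
Apply Lemma~\ref{lem:stable} to the vector with $v_1=1$, $v_2=-1$ and all other entries zero. This gives $\kappa\le(1-\kappa u)/((\Delta-1)u)$, that is, $\kappa u\le1/\Delta$. Therefore
\[
\kappa\Delta\le\frac1u\le q+\lambda\Big(1+\frac1{\Delta-1}\Big)^{\Delta-1}\le q+\ee\lambda,
\]
contrary to the hypothesis.
\end{proof}

\appendix

\section{Short Cycles}\label{sec:cycles}

We prove Lemma~\ref{lem:girth} by a switching argument in the style of \cite{McKay}, using only switchings that preserve the profile.

\begin{proof}[Proof of Lemma~\ref{lem:girth}]
Fix $\theta,\kappa>0$ so small that every $\theta$-typical profile has $m_{st}\ge\kappa n$ for all $st\in\Ec$. By Lemma~\ref{lem:typical}, these profiles account for a $1-o(1)$ fraction of $\E[Z_G(\eta^\circ)^2]$. Fix such a profile $(\xi,a,m)$ and an assignment of spins of $\Cb$ to the vertices that agrees with $\xi$ and $a$. Let $\Uc$ be the set of pairings whose edge counts under this assignment are $m$. The assignment has the same weight in all of them. So it suffices to show that a constant fraction of $\Uc$ consists of $(r,g)$-graphs, uniformly in the choices made.

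Give each half-edge the spin of its vertex. A \emph{switching} replaces two pairs $\{i,j\},\{i',j'\}$ by $\{i,j'\},\{i',j\}$, where $i,i'$ have equal spins and $j,j'$ have equal spins. Switchings preserve $\Uc$.

We first claim that any $\ell\le g$ prescribed disjoint pairs occur together in an $O(n^{-\ell})$ fraction of $\Uc$. In a pairing that contains all of them, the last pair $\{i,j\}$ can be switched with at least $\kappa n-\ell$ unprescribed pairs. The result contains the first $\ell-1$ pairs, and the switching can be recovered from the new partners of $i$ and $j$. The claim follows by induction on $\ell$.

Call a cycle \emph{short} if its length is less than $g$; loops and double edges count as cycles. There are $O(n^\ell)$ possible cycles of length $\ell$, and $O(n^{\ell-1})$ possible paths of length $\ell$ between terminals. By the claim, only an $O(1/n)$ fraction of $\Uc$ has two terminals at distance less than $g$. By the claim and Markov's inequality, there is a constant $K$ such that at least half of $\Uc$ has at most $K$ short cycles.

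Let $\Uc_k$ be the set of pairings in $\Uc$ with exactly $k$ short cycles, and let $1\le k\le K$. In a pairing from $\Uc_k$, choose a pair $\{i,j\}$ on a short cycle. Switch it with a pair $\{i',j'\}$ of the same type that lies on no short cycle and is at distance more than $g$ from $\{i,j\}$. There are at least $\kappa n-O(1)$ choices.

This switching creates no short cycle. A short cycle through exactly one new pair would contradict the distance condition. By the same condition, a short cycle through both new pairs would contain an old path between the vertices of $i'$ and $j'$, and then $\{i',j'\}$ would have been on a short cycle. So the new pairing has fewer than $k$ short cycles.

In the new pairing, the vertices of $i$ and $j$ are still at distance less than $g$. Given that pairing, there are thus $O(n)$ possibilities for $(i,j)$, and they determine the switching. Double counting gives $|\Uc_k|\le K'\sum_{k'<k}|\Uc_{k'}|$ for a constant $K'$. Hence
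\[
\tfrac12|\Uc|\le\sum_{k\le K}|\Uc_k|\le(1+K')^K|\Uc_0|.
\]
After discarding the $O(1/n)$ fraction of $\Uc$ in which two terminals are close, a constant fraction of $\Uc$ remains, and it consists of $(r,g)$-graphs.
\end{proof}

\end{document}
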